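\documentclass[10pt]{report}
\usepackage{amsmath,amssymb,amsthm}

\title{On the centres of $2$-knot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\R{\mathbb{R}}
\def\F{\mathbb{F}}
\def\PP{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}

\newtheorem*{thmknots}{Theorem \ref{Thm:knots}}
\newtheorem*{thmlinks}{Theorem \ref{Thm:links}}
\newtheorem*{thmcentre}{Theorem \ref{Thm:centre}}
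\newtheorem*{coraspherical}{Corollary \ref{Cor:aspherical}}
\newtheorem*{thmquotient}{Theorem \ref{Thm:quotient}}
\newtheorem*{thmvanishing}{Theorem \ref{Thm:vanishing}}

\begin{document}

\maketitle

\chapter*{Abstract}

This paper proves that the group of a knotted $2$-sphere in $S^4$ has finitely generated centre, and that the group of a $2$-link with more than one component has trivial centre. These results answer both parts of Hillman's Problem 1.57 in Kirby's list \cite{Kirby97}.

\medskip

The hard case of the first result is the one in which surgery on the knot gives an aspherical manifold. We settle it with a theorem that holds in all dimensions: every group of type $FP$ has finitely generated centre. In particular this is true of the fundamental group of every closed aspherical manifold.

\medskip

The main tool is a vanishing theorem for an arbitrary finitely generated group. In all large degrees, every cohomology class with real coefficients has a representative that is zero on each simplex whose vertices form a path in the Cayley graph. The proof combines Hadamard's determinant inequality with the Lov\'asz local lemma.

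\tableofcontents

\chapter*{List of symbols}

\begin{tabular}{cl}
Symbol & Meaning \\ \hline
$\zeta G$ & The centre of a group $G$\\
$\cd_\Q G$ & The rational cohomological dimension of $G$\\
$\pd$ & Projective dimension\\
$M(L)$ & The closed $4$-manifold obtained by surgery on a $2$-link $L$\\
$\widetilde{M}$ & The universal cover of $M$\\
$\chi$ & Euler characteristic\\
$B(g,r)$ & The closed ball of radius $r$ about $g$ in a word metric $d$\\
$\Delta$ & The finitely supported probability measures on $G$\\
$\Sigma$ & The simplex $\{1\geq t_1\geq\dots\geq t_m\geq 0\}\subset\R^m$\\
$\PP$ & Probability\\
$\F_p$ & The field with $p$ elements
\end{tabular}

\chapter{Introduction}

This chapter describes the question we shall answer, what was known about it, and the point at which the usual methods stop. A full account of $2$-knot groups may be found in Hillman's book \cite{Hillman02}.

\section{What can the centre of a knot group be?}

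An \emph{$n$-knot} is a locally flat $n$-sphere in $S^{n+2}$, and an \emph{$n$-link} is a finite disjoint union of $n$-knots. The \emph{group} of a knot or link is the fundamental group of its complement.

For $n=1$ the centre of a knot group is trivial or infinite cyclic, and the torus knots are the only non-trivial knots with a non-trivial centre \cite{BurdeZieschang66}. For $n\geq3$ there is far more freedom: Hausmann and Kervaire \cite{HausmannKervaire78} realised every finitely generated abelian group as a centre.

The case $n=2$ lies in between. The groups $0$, $\Z/2$, $\Z$, $\Z\oplus\Z/2$ and $\Z^2$ all occur, and Hillman showed that the centre has rank at most $2$ \cite{Hillman81,Hillman02}. A bound on the rank does not exclude groups such as $\Z[\frac12]$ or $\Q$. Neither does finite presentability, as Abels \cite{Abels79} found a finitely presented group with centre $\Z[\frac1p]$. Hillman asked the following questions \cite[Problem 1.57]{Kirby97}.
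\begin{itemize}
\item[(A)] Must the centre of a $2$-knot group be finitely generated?
\item[(B)] Must the centre be trivial for a $2$-link with two or more components?
\end{itemize}
In (B) the centre was known to be a torsion group \cite{Hillman02}. We know of no published answer to either question.

\section{A homological approach to the centre}
\label{Sec:approach}

Each component of a $2$-link $L$ has a neighbourhood $S^2\times D^2$ \cite{FreedmanQuinn}. Replacing these by copies of $D^3\times S^1$ gives a closed orientable $4$-manifold $M(L)$. Its fundamental group is the link group $\pi$, and if $L$ has $\mu$ components then
\[ \chi(M(L))=2-2\mu. \]
So small an Euler characteristic leaves little room for $\pi_2$. Hillman \cite{Hillman81,Hillman02} and Eckmann \cite{Eckmann94} turned this observation into criteria for such a manifold to be aspherical. For a knot, a central element of infinite order forces $M(L)$ to be aspherical, apart from some exceptional cases in which the centre is easy to understand.

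\subsection{Where the homological method gets stuck}

We are left asking whether a closed aspherical manifold has a fundamental group with finitely generated centre. This is itself an old problem, which arises in the study of torus actions (see \cite{LeeRaymond10}). In dimension $3$ it is answered by the Seifert fibre space theorem, which Bowditch \cite{Bowditch04} extended to Poincar\'e duality groups. No such structure theorem holds in high dimensions, where a central element need not come from a circle action \cite{CWY13}.

Suppose that the centre of $\pi$ were $\Z[\frac12]$, and let $z$ be a non-trivial central element. Then $G=\pi/\langle z\rangle$ is of type $FP_\infty$ and has finite cyclic subgroups of unbounded order. By a result of Kropholler \cite{Kropholler93} this is impossible, \emph{provided that $\cd_\Q G$ is finite}. However, the Gysin sequence only says that the cohomology of $G$ is eventually periodic. It does not stop all the powers of the Euler class from being non-zero.

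The same difficulty appears in the cyclic homology of group rings, where it underlies a conjecture of Burghelea \cite{Burghelea85}. Eckmann \cite{Eckmann86} overcame it for several classes, including linear and soluble groups of finite homological dimension. A $2$-knot group need not belong to any of them.

\section{Simplices of small volume}

Our way round the difficulty is to use the periodicity. A periodic resolution involves only finitely many group elements, however high the degree. It therefore maps into the part of the bar resolution spanned by simplices $(g_0,\dots,g_m)$ whose consecutive vertices are adjacent in one fixed Cayley graph. In natural coordinates such a simplex has volume $1/m!$, and this is small enough to overcome the exponential growth of the group.

The principle that small volume forces homological triviality has a long history. It goes back to Gromov's smoothing technique \cite{Gromov82}, and was developed in the work of Guth \cite{Guth17}, Papasoglu \cite{Papasoglu20} and Nabutovsky \cite{Nabutovsky22} on Urysohn width. Braun and Sauer \cite{BraunSauer21} and Alpert \cite{Alpert24} made such arguments equivariant by means of an auxiliary space with an invariant measure.

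The closest precedent we know is OpenAI's recent proof of the Bass trace conjecture \cite{OpenAI26}. As we recall it, that proof uses separating filtrations to show that certain cycles of large degree, arising from an idempotent matrix, are boundaries. The strategy of attacking powers of an Euler class in this way should be credited there. We do not use any statement from these papers.

Our argument uses the exponentially shifted distance functions of Miller, Peng and Xu \cite{MPX13} and the resampling procedure of Moser and Tardos \cite{MoserTardos10}. The periodic resolutions are Eisenbud's \cite{Eisenbud80}.

\section{Outline and main results}

\subsection{Knots and links}

Both of Hillman's questions have a positive answer.

\begin{thmknots}
If $M$ is a closed orientable $4$-manifold with $\chi(M)=0$ then the centre of $\pi_1(M)$ is finitely generated. In particular, every $2$-knot group has finitely generated centre.
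\end{thmknots}

\begin{thmlinks}
If $M$ is a closed orientable $4$-manifold with $\chi(M)<0$ then the centre of $\pi_1(M)$ is trivial. In particular, the group of a $2$-link with at least two components has trivial centre.
\end{thmlinks}

Theorem \ref{Thm:links} is much the easier of the two, and is independent of Chapters \ref{Ch:vanishing} and \ref{Ch:FP}.

\subsection{Groups of type $FP$}

The aspherical case of Theorem \ref{Thm:knots} needs neither duality nor low dimension.

\begin{thmcentre}
Every group of type $FP$ over $\Z$ has finitely generated centre.
\end{thmcentre}

\begin{coraspherical}
Let $\pi$ be the fundamental group of a closed aspherical $n$-manifold. Then $\zeta\pi\cong\Z^r$ for some $r\leq n$, and $\pi/\zeta\pi$ is a Poincar\'e duality group of dimension $n-r$ over $\Q$.
\end{coraspherical}

These follow once the missing finiteness statement has been supplied.

\begin{thmquotient}
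Let $\pi$ be of type $FP$ over $\Q$ and let $z\in\zeta\pi$ have infinite order. Then $\pi/\langle z\rangle$ is of type $FP$ over $\Q$.
\end{thmquotient}

This in turn rests on the next theorem. A simplex $(g_0,\dots,g_m)$ is called \emph{short} if $g_{j-1}^{-1}g_j\in S$ for every $j$.

\begin{thmvanishing}
Let $S$ be a finite symmetric generating set of a group $G$, with $1\in S$. There is an integer $m_0$, depending only on $|S|$, with the following property. For every $m\geq m_0$ and every $\R G$-module $V$, each class in $H^m(G;V)$ is represented by a homogeneous cocycle which is zero on all short simplices.
\end{thmvanishing}

\subsection{Outline}

\begin{itemize}
\item \textbf{Chapter 2:} Standard facts from the cohomology of groups, and an invariant form of the local lemma.
\item \textbf{Chapter 3:} The proof of the vanishing theorem.
\item \textbf{Chapter 4:} Its application to central quotients and to groups of type $FP$.
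\item \textbf{Chapter 5:} The answers to questions (A) and (B).
\item \textbf{Chapter 6:} Some questions that our method leaves open.
\end{itemize}

\chapter{Background}

Here we collect the results that will be needed later. None of them is new. Manifolds are topological and connected, and we use the fact that a closed manifold has the homotopy type of a finite complex.

\section{Cohomology of groups}

\begin{definition}
A module is of \emph{type $FP_\infty$} if it has a resolution by finitely generated projective modules, and of \emph{type $FP$} if it has such a resolution of finite length. A group $G$ is of one of these types \emph{over} a ring $k$ if the trivial $kG$-module $k$ is.
\end{definition}

The fundamental group of a finite aspherical complex is of type $FP$ over $\Z$, and hence over $\Q$. The following facts are in \cite[Chapter VIII]{Brown} and \cite[Sections 1 and 2]{Bieri}.

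\begin{proposition}
\label{Prop:standard}\mbox{}
\begin{enumerate}
\item A module is of type $FP$ if and only if it is of type $FP_\infty$ and has finite projective dimension.
\item If two terms of a short exact sequence of modules are of type $FP_\infty$, so is the third.
\item If a group and a normal subgroup are both of type $FP_\infty$ over $\Z$, so is the quotient.
\item Let $k$ be $\Z$ or $\Q$. If $G$ is of type $FP_\infty$ over $k$ then $G$ is finitely generated, and $H^*(G;-)$ commutes with direct limits of $kG$-modules.
\item A group of type $FP$ over $\Z$ is torsion-free, and the rank of any free abelian subgroup is at most the cohomological dimension of the group.
\end{enumerate}
\end{proposition}

If $A\cong\Z^r$ is central in $\pi$, with quotient $G$, then $H^q(A;k\pi)$ is $kG$ for $q=r$ and is zero otherwise. The spectral sequence of the extension therefore gives
\begin{equation}
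\label{Eq:shift}
H^{i}(\pi;k\pi)\cong H^{i-r}(G;kG).
\end{equation}

An \emph{$m$-simplex} of $G$ is a tuple $(g_0,\dots,g_m)\in G^{m+1}$. Let $C_m(G)$ be the rational vector space with the $m$-simplices as basis. With the diagonal left action and the usual boundary map, $C_*(G)$ is a free resolution of $\Q$ over $\Q G$. Thus, for a $\Q G$-module $V$, the groups $H^m(G;V)$ are computed by \emph{homogeneous cochains}, meaning equivariant functions $G^{m+1}\to V$. Antisymmetrisation is a chain map of $C_*(G)$ covering the identity of $\Q$, so every class has an alternating representative.

\section{Ends}

A finitely generated group has $0$, $1$, $2$ or infinitely many ends (see \cite{ScottWall79}). With $0$ or $2$ ends it is virtually cyclic. With infinitely many ends it has finite centre, by Stallings' theorem. This gives the first part of the next proposition. The second is the usual cohomological description of ends.

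\begin{proposition}
\label{Prop:ends}
Let $G$ be a finitely generated group.
\begin{enumerate}
\item If $G$ is not one-ended then $\zeta G$ is finitely generated.
\item If $G$ is one-ended then $H^0(G;kG)=H^1(G;kG)=0$ for $k=\Z$ and for every field $k$.
\end{enumerate}
\end{proposition}

\section{An invariant local lemma}

A countable group $G$ acts on the space $[0,\infty)^G$ of \emph{weights} $w=(w_h)$ by $(gw)_h=w_{g^{-1}h}$. We shall need a random choice of weights which is invariant and which avoids all the translates of a rare event. Kun \cite{Kun13} and Bernshteyn \cite{Bernshteyn19} have obtained statements of this kind from the argument of Moser and Tardos \cite{MoserTardos10}. We include that argument for completeness.

\begin{lemma}
\label{Lemma:local}
Let $B\subset G$ be finite and non-empty, and suppose that $B$ meets $gB$ for at most $D$ elements $g$. Let $A\subset[0,\infty)^G$ be a Borel set depending only on the coordinates in $B$. Suppose that $A$ has probability $p$ when the $w_h$ are independent with a common law $\nu$. If $epD<1$ then there is a $G$-invariant Borel probability measure on $[0,\infty)^G$ for which every translate $gA$ is a null set.
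\end{lemma}

\begin{proof}
\textbf{Step 1: The procedure.} Call $g$ and $g'$ \emph{neighbours} if $gB$ meets $g'B$, allowing $g=g'$. Take independent random variables $w_h^j$ ($h\in G$, $j\geq0$) with law $\nu$, and $\xi_g^n$ ($g\in G$, $n\geq1$) uniform on $[0,1]$. The \emph{current weight} of $h$ is $w_h^j$, where $j$ is the number of times that $h$ has been resampled so far.

In round $n$, an element $g$ is \emph{chosen} if the current weights lie in $gA$ and $\xi_g^n>\xi_{g'}^n$ for all neighbours $g'\neq g$. For each chosen $g$ we resample every $h\in gB$. Two different elements chosen in the same round are never neighbours.

\medskip

\textbf{Step 2: Each element is chosen only finitely often.} Suppose that $g$ is chosen in round $n$. We build a finite rooted tree with vertices labelled by elements of $G$, starting from a root labelled $g$. Go through the rounds $n-1,\dots,1$ in that order. Whenever an element $g'$ chosen in the round is a neighbour of a label already present, add a vertex labelled $g'$. Make it a child of a deepest vertex whose label is a neighbour of $g'$.

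Write $g_v$ for the label of a vertex $v$. If two vertices have neighbouring labels then they come from different rounds, and the one from the earlier round is strictly deeper. Also, if $h\in g_vB$ then every resampling of $h$ before the round of $v$ is recorded by a vertex. So at the start of that round the weight of $h$ is $w_h^j$, where $j$ counts the vertices $u$ deeper than $v$ with $h\in g_uB$.

These pairs $(h,j)$ depend only on the labelled tree, and different vertices use different pairs. For the tree to arise, the variables used by each $v$ must satisfy the condition defining $g_vA$. Hence a given tree with $k$ vertices arises with probability at most $p^k$.

The children of a vertex have distinct labels, all of them neighbours of its own label. The number of possible trees with $k$ vertices is thus at most the number of $k$-vertex rooted subtrees of the infinite $D$-ary tree, which is at most $\binom{Dk}{k}\leq(eD)^k$. Different rounds $n$ give trees with different numbers of vertices labelled $g$. So the expected number of times that $g$ is chosen is at most $\sum_{k\geq1}(epD)^k<\infty$.

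\medskip

\textbf{Step 3: The limit.} By Step 2, almost surely each weight is eventually constant. The law of the limit is invariant, because the procedure commutes with translation. Almost surely there are infinitely many rounds in which $\xi_g^n$ is the largest among the neighbours of $g$. If the limit lay in $gA$ then $g$ would be chosen in all but finitely many of those rounds, contrary to Step 2.
\end{proof}

\chapter{Cocycles which vanish on short simplices}
\label{Ch:vanishing}

In this chapter we prove Theorem \ref{Thm:vanishing}. The plan is to subdivide each simplex finely and to label the new vertices by nearby group elements, using a random but invariant rule. If no small $m$-simplex receives $m+1$ different labels, an alternating cocycle is zero on the labels.

\begin{notation}
Throughout the chapter, $S$ is a finite symmetric generating set of $G$ containing $1$. We may assume that $G$ is non-trivial, so that $s=|S|\geq2$. Let $d$ be the left-invariant word metric. Then $|B(g,r)|\leq s^r$, and there are $s^m$ short $m$-simplices with a given first vertex. We take $m\geq1$.
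\end{notation}

\section{From weights to labels}

Let $\Delta$ be the convex set of finitely supported probability measures on $G$. We identify $g\in G$ with the point mass $\delta_g$, and let $G$ act on $\Delta$ by translation. For $h\in G$ define an affine function on $\Delta$ by
\[ f_h(x)=\sum_{g\in G}x(g)\,d(h,g). \]

\begin{definition}
Given weights $w\in[0,m]^G$, the \emph{score} of $h$ at $x\in\Delta$ is $u_h(x)=w_h-f_h(x)$. An element with the highest score is a \emph{winner} at $x$. We write $F_w(x)\in\Delta$ for the uniform measure on the winners.
\end{definition}

Any $h$ scoring at least as well as the identity has $f_h(x)\leq f_1(x)+m$. So winners exist, and they lie in a finite set which does not depend on $w$. For fixed $x$, then, $F_w(x)$ is a Borel function of $w$ with finitely many values. Moreover
\begin{equation}
\label{Eq:equivariant}
F_{gw}(gx)=gF_w(x).
\end{equation}

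Let $\sigma=(g_0,\dots,g_m)$ be a short simplex. The set $\Sigma=\{1\geq t_1\geq\dots\geq t_m\geq0\}$ has volume $1/m!$, and the affine map
\[ x_\sigma\colon\Sigma\to\Delta,\qquad x_\sigma(t)=\delta_{g_0}+\sum_{j=1}^m t_j(\delta_{g_j}-\delta_{g_{j-1}}) \]
takes its vertices to $g_0,\dots,g_m$. Since $\sigma$ is short,
\begin{equation}
\label{Eq:slopes}
f_h(x_\sigma(t))=d(h,g_0)+\sum_{j=1}^m a_{h,j}t_j,\qquad a_{h,j}=d(h,g_j)-d(h,g_{j-1})\in\{-1,0,1\}.
\end{equation}
For $w\in[0,m]^G$ and $x=x_\sigma(t)$ it follows that $u_{g_0}(x)\geq-m$ and $u_h(x)\leq 2m-d(h,g_0)$. Hence every winner at $x$ lies in the finite set
\[ H_\sigma=B(g_0,4m). \]

\begin{definition}
For $\eps\geq0$, let $T_\sigma(\eps)$ be the set of $w\in[0,\infty)^G$ such that
\begin{enumerate}
\item $w_h\leq m$ for all $h\in H_\sigma$, and
\item for some $t\in\Sigma$, at least $m+1$ of the numbers $w_h-f_h(x_\sigma(t))$, $h\in H_\sigma$, are within $\eps$ of the largest of them.
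\end{enumerate}
\end{definition}

This is a compact condition on the finitely many weights indexed by $H_\sigma$. We think of $T_\sigma(0)$ as the event that there is an $(m+1)$-way tie somewhere in $\sigma$.

\section{Ties are rare}

Put $\beta=9\log s$. In this section the weights are independent, with $\PP(w_h>y)=e^{-\beta y}$ for $y\geq0$. Their density $\rho$ satisfies
\begin{equation}
\label{Eq:hazard}
\rho(y)\leq\beta\,\PP(w_h>y)\quad\text{for all }y\in\R.
\end{equation}

\begin{lemma}
\label{Lemma:ties}
For every short $m$-simplex $\sigma$,
\[ \PP(T_\sigma(0))\leq p_m:=\frac{2m\,\beta^{m+1}(m+1)^{(m+1)/2}}{m!}. \]
\end{lemma}

\begin{proof}
Abbreviate $H_\sigma$ to $H$ and $f_h(x_\sigma(t))$ to $f_h(t)$. For a subset $I\subset H$ with $m+1$ elements, let $E_I$ be the event that some $(y,t)\in[-m,m]\times\Sigma$ satisfies
\begin{equation}
\label{Eq:tie}
w_h=y+f_h(t)\quad(h\in I),\qquad w_h\leq y+f_h(t)\quad(h\in H\setminus I).
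\end{equation}
When the weights on $H$ are at most $m$, the highest score $y$ lies in $[-m,m]$. So $T_\sigma(0)$ is contained in the union of the $E_I$.

Consider the affine map
\[ \Phi_I\colon\R\times\R^m\to\R^I,\qquad (y,t)\mapsto (y+f_h(t))_{h\in I}. \]
By (\ref{Eq:slopes}), its linear part is a square matrix with rows $(1,a_{h,1},\dots,a_{h,m})$. Each row has length at most $\sqrt{m+1}$. By Hadamard's inequality the determinant has absolute value at most
\[ J=(m+1)^{(m+1)/2}. \]

Fix the weights outside $I$, and let $\Omega\subset[-m,m]\times\Sigma$ be the set on which the inequalities in (\ref{Eq:tie}) hold. Then $E_I$ occurs exactly when $(w_h)_{h\in I}\in\Phi_I(\Omega)$. Changing variables, this has probability at most
\[ J\int_\Omega\prod_{h\in I}\rho(y+f_h(t))\,dy\,dt. \]
(If $\Phi_I$ is singular then its image is a null set, and the bound still holds.) We now average over the weights outside $I$ and use (\ref{Eq:hazard}) to get
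\[ \PP(E_I)\leq J\beta^{m+1}\int_\Sigma\int_{-m}^m\ \prod_{h\in I}\PP\bigl(w_h>y+f_h(t)\bigr)\prod_{h\in H\setminus I}\PP\bigl(w_h\leq y+f_h(t)\bigr)\,dy\,dt. \]
For fixed $(y,t)$, the integrand is the probability that the set $\{h\in H: w_h>y+f_h(t)\}$ equals $I$. These events are disjoint for different $I$, so the integrands add up to at most $1$. The domain of integration has volume $2m/m!$, and the lemma follows.
\end{proof}

Since $m!\geq(m/e)^m$, we have $C^mp_m\to0$ for every constant $C$. This is enough to remove all the ties at once.

\begin{proposition}
\label{Prop:noties}
There is an $m_0$, depending only on $s$, such that the following holds for every $m\geq m_0$. There exist $\eps>0$ and a $G$-invariant probability measure $\lambda$ on $[0,m]^G$ with $\lambda(T_\sigma(\eps))=0$ for every short $m$-simplex $\sigma$.
\end{proposition}

\begin{proof}
As $\Sigma$ is compact and $H_\sigma$ is finite, the sets $T_\sigma(\eps)$ decrease to $T_\sigma(0)$ when $\eps$ decreases to $0$. We may therefore choose $\eps>0$ so that $\PP(T_\sigma(\eps))\leq2p_m$ for each of the $s^m$ short simplices with first vertex $1$.

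Let $A$ be the union of these $s^m$ events and the event $\{w_1>m\}$. It depends only on the weights in $B=B(1,4m)$, and its probability is
\[ p\leq 2s^mp_m+s^{-9m}. \]
If $gB$ meets $B$ then $g\in B(1,8m)$, so we may take $D=s^{8m}$. Then
\[ pD\leq 2s^{9m}p_m+s^{-m}, \]
which is less than $1/e$ once $m$ is large in terms of $s$. Let $\lambda$ be the measure given by Lemma \ref{Lemma:local}. The translates of $A$ contain all the events $\{w_h>m\}$ and all the events $T_\sigma(\eps)$, so these are null sets.
\end{proof}

\section{Subdivision and the vanishing theorem}

\begin{theorem}
\label{Thm:vanishing}
Let $S$ be a finite symmetric generating set of a group $G$, with $1\in S$. There is an integer $m_0$, depending only on $|S|$, with the following property. For every $m\geq m_0$ and every $\R G$-module $V$, each class in $H^m(G;V)$ is represented by a homogeneous cocycle which is zero on all short simplices.
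\end{theorem}

\begin{proof}
Take $m_0$, $\eps$ and $\lambda$ from Proposition \ref{Prop:noties}, and let $\varphi\colon G^{m+1}\to V$ be an alternating cocycle representing the class.

\medskip

\textbf{Step 1: Extending the cocycle.} Let $L_k$ be the real vector space with basis the tuples $(x_0,\dots,x_k)$ of points of $\Delta$. With the usual boundary $\partial$, this is a complex of $G$-modules containing $C_*(G)$. Extend $\varphi$ to $L_m$ by
\[ \varphi(x_0,\dots,x_m)=\sum_{g_0,\dots,g_m}x_0(g_0)\cdots x_m(g_m)\,\varphi(g_0,\dots,g_m). \]
The extension is equivariant. It is a cocycle because each $x_i$ has total mass $1$. Since $\varphi$ is alternating,
\begin{equation}
\label{Eq:few}
\varphi(x_0,\dots,x_m)=0\quad\text{if all the $x_i$ are supported in one set of at most $m$ elements.}
\end{equation}

\medskip

\textbf{Step 2: Replacing points by winners.} Define
\[ \psi(x_0,\dots,x_m)=\int\varphi(F_wx_0,\dots,F_wx_m)\,d\lambda(w) \]
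and
\[ \eta(x_0,\dots,x_{m-1})=\int\sum_{i=0}^{m-1}(-1)^i\varphi(x_0,\dots,x_i,F_wx_i,\dots,F_wx_{m-1})\,d\lambda(w). \]
Each integrand takes finitely many values in $V$, so the integrals are finite linear combinations. Both cochains are equivariant, by (\ref{Eq:equivariant}) and the invariance of $\lambda$.

For each $w$, the prism operator
\[ (x_0,\dots,x_k)\mapsto\sum_{i=0}^k(-1)^i(x_0,\dots,x_i,F_wx_i,\dots,F_wx_k) \]
is a chain homotopy from the identity of $L_*$ to the map induced by $F_w$. Applying the cocycle $\varphi$ and integrating gives $\psi-\varphi=\eta\circ\partial$.

\medskip

\textbf{Step 3: Subdividing.} Barycentric subdivision is a chain map $\mathrm{Sd}\colon L_*\to L_*$ which is chain homotopic to the identity. Both the map and the homotopy commute with affine maps \cite[proof of Proposition 2.21]{Hatcher}, so they are equivariant. For any $N$, therefore, the restriction of $\psi\circ\mathrm{Sd}^N$ to $G^{m+1}$ is a homogeneous cocycle in the class of $\varphi$. Choose $N$ so that every simplex in the $N$-th barycentric subdivision of $\Sigma$ has diameter at most $\eps/2$ in the $\ell^1$ norm.

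Let $\sigma$ be short. Then $\mathrm{Sd}^N\sigma$ is a signed sum of tuples $(x_0,\dots,x_m)$, each of which is the image under $x_\sigma$ of the vertices of one of these small simplices. By (\ref{Eq:slopes}), $|u_h(x_i)-u_h(x_0)|\leq\eps/2$ for all $h$ and $i$. If $h$ is a winner at some $x_i$, then $h\in H_\sigma$ and
\[ u_h(x_0)\geq u_h(x_i)-\tfrac{\eps}{2}\geq u_{h'}(x_i)-\tfrac{\eps}{2}\geq u_{h'}(x_0)-\eps\quad\text{for all }h'. \]
For $\lambda$-almost every $w$ we have $w\notin T_\sigma(\eps)$, so at most $m$ elements $h$ have this property. Thus $F_wx_0,\dots,F_wx_m$ are all supported in one set of at most $m$ elements. By (\ref{Eq:few}), $\psi(x_0,\dots,x_m)=0$. Hence $\psi(\mathrm{Sd}^N\sigma)=0$.
\end{proof}

\begin{remark}
We have made no assumption on the growth of $\varphi$. This is why it is not enough for ties to be rare, and why the local lemma is needed.
\end{remark}

\begin{example}
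The averaging in Step 2 cannot be avoided. If $G=S=\Z/2$ then every simplex is short, but $H^m(G;\Z)\neq0$ for all even $m$.
\end{example}

\chapter{Centres of groups of type $FP$}
\label{Ch:FP}

We now apply the vanishing theorem to central quotients. It shows that they have finite rational dimension, and from this we bound the orders of their torsion elements.

\section{Periodic resolutions}

Call a resolution $(P_*,\partial_*)$ \emph{eventually periodic} if there is a $q\geq1$ such that $P_{k+q}=P_k$ and $\partial_{k+q}=\partial_k$ for all large $k$.

\begin{proposition}
\label{Prop:periodic}
Suppose that $\Q$ has an eventually periodic resolution $P_*$ by finitely generated projective $\Q G$-modules. Then $G$ is of type $FP$ over $\Q$.
\end{proposition}

\begin{proof}
By Proposition \ref{Prop:standard}, $G$ is finitely generated and it suffices to show that $\cd_\Q G$ is finite.

Write each $P_k$ as a direct summand of a free module $E_k$ with a finite basis, making the choices periodically for large $k$. Extend the differentials and the augmentation $\alpha\colon P_0\to\Q$ by zero on the complementary summands. This makes $E_*$ an augmented complex, not necessarily exact, with $P_*$ as a subcomplex. Only finitely many matrices occur as its differentials. So there is a finite symmetric generating set $S\ni1$ which contains the support of every entry of every one of them.

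Let $c(g_0,\dots,g_k)=(1,g_0,\dots,g_k)$ be the cone operator on $C_*(G)$. Define $\Q G$-linear maps $\theta\colon E_k\to C_k(G)$ on basis elements $b$ by
\[ \theta(b)=\alpha(b)\cdot(1)\quad(k=0),\qquad \theta(b)=c\,\theta(\partial b)\quad(k>0). \]
As $c$ contracts the augmented complex, $\theta$ is an augmentation-preserving chain map.

We claim that each $\theta(b)$ is a combination of short simplices with first vertex $1$. This is clear in degree $0$. If it holds in degree $k-1$, then $\theta(\partial b)$ is a combination of short simplices with first vertex in $S$, and the cone on such a simplex is short. Translates of short simplices are short, so the whole image of $\theta$ lies in the span of the short simplices.

The restriction $\theta\colon P_*\to C_*(G)$ is a map of projective resolutions of $\Q$, so it induces an isomorphism on cohomology with any coefficients. Let $V$ be an $\R G$-module and $m\geq m_0$. By Theorem \ref{Thm:vanishing}, every class in $H^m(G;V)$ has a representative whose composite with $\theta$ is zero. Hence $H^m(G;V)=0$. Any $\Q G$-module $U$ is a direct summand of $U\otimes_\Q\R$, so $\cd_\Q G<m_0$.
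\end{proof}

\begin{example}
Periodicity cannot simply be dropped. Thompson's group $F$ is of type $FP_\infty$ and has infinite rational cohomological dimension \cite{BrownGeoghegan84}.
\end{example}

The resolution in the next proof is the one that Eisenbud \cite{Eisenbud80} constructed for commutative hypersurface rings.

\begin{theorem}
\label{Thm:quotient}
Let $\pi$ be of type $FP$ over $\Q$ and let $z\in\zeta\pi$ have infinite order. Then $\pi/\langle z\rangle$ is of type $FP$ over $\Q$.
\end{theorem}

\begin{proof}
Put $G=\pi/\langle z\rangle$, $\Lambda=\Q\pi$ and $f=z-1$. The element $f$ is central and is not a zero divisor, and $\Lambda/f\Lambda=\Q G$. So $\Q G$ is of type $FP$ as a $\Lambda$-module, with $\pd_\Lambda\Q G\leq1$.

Let $K_0=\Q$. Suppose that $K_i$ is a $\Q G$-module which is of type $FP$ over $\Lambda$, and choose an exact sequence
\begin{equation}
\label{Eq:syzygy}
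0\to K_{i+1}\to(\Q G)^{n_i}\to K_i\to0
\end{equation}
with $n_i$ finite. The long exact sequence for $\Ext_\Lambda$ gives
\[ \pd_\Lambda K_{i+1}\leq\max\{1,\ \pd_\Lambda K_i-1\}, \]
and $K_{i+1}$ is of type $FP$ over $\Lambda$ by Proposition \ref{Prop:standard}. After finitely many steps we reach a module $K=K_j$ with a resolution
\[ 0\to P'\xrightarrow{a}P\to K\to0 \]
by finitely generated projective $\Lambda$-modules.

Since $f$ kills $K$, there is a map $b\colon P\to P'$ with $ab=f$. This shows that $b$ is injective. Also $aba=af$, so $ba=f$. Consider the complex of $\Q G$-modules
\[ \cdots\xrightarrow{b}P'/fP'\xrightarrow{a}P/fP\xrightarrow{b}P'/fP'\xrightarrow{a}P/fP\to K\to0. \]
It is exact: if $ax=fy=aby$ then $x=by$, and if $by=fx=bax$ then $y=ax$. Splicing it to the sequences (\ref{Eq:syzygy}) gives an eventually periodic resolution of $\Q$ by finitely generated projective $\Q G$-modules. Now apply Proposition \ref{Prop:periodic}.
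\end{proof}

\section{Bounding the torsion}

The next lemma is a special case of Kropholler's result \cite{Kropholler93}, and has a short proof.

\begin{lemma}
\label{Lemma:torsion}
Suppose that $G$ is of type $FP_\infty$ over $\Z$ and that $\cd_\Q G$ is finite. Then there is an integer $N\geq1$ such that $g^N=1$ for every $g\in G$ of finite order.
\end{lemma}

\begin{proof}
Choose $n\geq\max\{1,\cd_\Q G\}$ and a free resolution $P_*$ of $\Z$ over $\Z G$. Let $K$ and $K'$ be the image and kernel of $P_n\to P_{n-1}$. The extension $0\to K'\to P_n\to K\to0$ has a class in
\[ \Ext^1_{\Z G}(K,K')\cong H^{n+1}(G;K'). \]
By Proposition \ref{Prop:standard}(4), $H^{n+1}(G;K')\otimes\Q\cong H^{n+1}(G;K'\otimes\Q)=0$. So the class is killed by some $N\geq1$, which means that multiplication by $N$ on $K$ factors through $P_n$.

Let $C\subset G$ be a finite cyclic subgroup. The modules $P_i$ are free over $\Z C$, so $N$ kills $\Ext^j_{\Z C}(K,\Z)\cong H^{n+j}(C;\Z)$ for every $j\geq1$. When $n+j$ is even this group is cyclic of order $|C|$.
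\end{proof}

\section{The centre}

\begin{theorem}
\label{Thm:centre}
Every group of type $FP$ over $\Z$ has finitely generated centre.
\end{theorem}

\begin{proof}
Let $\pi$ be such a group. By Proposition \ref{Prop:standard}(5), $\zeta\pi$ is torsion-free of finite rank $r$. Choose independent elements $z_1,\dots,z_r$ of $\zeta\pi$. They generate a subgroup $A\cong\Z^r$ for which $\zeta\pi/A$ is a torsion group.

The image of $z_{i+1}$ in $\pi/\langle z_1,\dots,z_i\rangle$ is central and of infinite order. Applying Theorem \ref{Thm:quotient} $r$ times shows that $\pi/A$ is of type $FP$ over $\Q$. It is also of type $FP_\infty$ over $\Z$, by Proposition \ref{Prop:standard}(3). Let $N$ be the integer given by Lemma \ref{Lemma:torsion} for $\pi/A$. Then $z\mapsto z^N$ is an injective homomorphism from $\zeta\pi$ to $A$, so $\zeta\pi$ is finitely generated.
\end{proof}

Recall that $G$ is a \emph{Poincar\'e duality group of dimension $n$ over $\Q$} if it is of type $FP$ over $\Q$ and $H^*(G;\Q G)$ is one-dimensional and concentrated in degree $n$.

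\begin{corollary}
\label{Cor:aspherical}
Let $\pi$ be the fundamental group of a closed aspherical $n$-manifold. Then $\zeta\pi\cong\Z^r$ for some $r\leq n$, and $\pi/\zeta\pi$ is a Poincar\'e duality group of dimension $n-r$ over $\Q$.
\end{corollary}

\begin{proof}
The first statement follows from Theorem \ref{Thm:centre} and Proposition \ref{Prop:standard}(5). We may now take $A=\zeta\pi$ in the previous proof, so $\pi/\zeta\pi$ is of type $FP$ over $\Q$. Its cohomology with group ring coefficients is given by (\ref{Eq:shift}).
\end{proof}

\begin{example}
The word `centre' cannot be replaced by `abelian normal subgroup'. The group $\langle a,t\mid tat^{-1}=a^2\rangle$ is of type $FP$ and is also a $2$-knot group \cite{Hillman02}, but its commutator subgroup is $\Z[\frac12]$.
\end{example}

\chapter{Knots and links in the $4$-sphere}

In this chapter we return to Hillman's questions. The method is his \cite{Hillman81,Hillman02}: localise the group ring until only the middle homology survives, and then compare its rank with the Euler characteristic. We invert $z-1$ for a single central element $z$, which is allowed to have finite order.

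\begin{notation}
Let $M$ be a closed orientable $4$-manifold and $\pi=\pi_1(M)$. For $z\in\zeta\pi$ with $z\neq1$, write $R_z$ for the localisation $\Q\pi[(z-1)^{-1}]$. It is flat over $\Z\pi$.
\end{notation}

\section{Inverting $z-1$}

We first need a variant of Kaplansky's theorem that a square matrix over $\Q\pi$ with a one-sided inverse is invertible.

\begin{lemma}
\label{Lemma:finite}
If $P$ is an $R_z$-module with $P\oplus R_z^a\cong R_z^b$ then $a\leq b$. If $a=b$ then $P=0$.
\end{lemma}

\begin{proof}
Let $U\subset\ell^2(\pi)$ be the orthogonal complement of the vectors fixed by $z$. It is invariant under left and right multiplication by $\pi$, it contains the non-zero vector $z-1$, and $z-1$ acts injectively on it. In particular no power of $z-1$ is zero, so $R_z\neq0$.

We show that $XY=I$ implies $YX=I$ for $n\times n$ matrices over $R_z$. After multiplying by powers of $z-1$, we may suppose instead that $X$ and $Y$ are matrices over $\Q\pi$ with $XY=(z-1)^kI$. Then $Y$ acts injectively on $U^n$, commuting with the right action of $\pi$. The closure of its image has the same von Neumann dimension as $U^n$, so the image is dense \cite[Theorem 1.12]{Lueck02}. Now $(YX-(z-1)^kI)Y=0$, so $YX-(z-1)^kI$ kills $U^n$. In particular it kills the columns of $(z-1)I$, and so $YX=(z-1)^kI$ over $R_z$, as required.

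Finally, suppose that $P\oplus R_z^a\cong R_z^b$ with $a\geq b$. Projection gives a split surjection $R_z^b\to R_z^b$ with kernel $P\oplus R_z^{a-b}$. By the previous paragraph this kernel is zero.
\end{proof}

\begin{proposition}
\label{Prop:euler}
Suppose that $\pi$ has a central element $z\neq1$. Then $\chi(M)\geq0$. If $\chi(M)=0$ then every element of $H_2(\widetilde{M};\Q)$ is killed by a power of $z-1$.
\end{proposition}

\begin{proof}
Write $R=R_z$. The action of a central element on a coefficient module induces the identity on the homology and cohomology of $\pi$ \cite[III.8]{Brown}. Since $z-1$ is invertible in $R$, we get $H_*(\pi;R)=0$ and $H^*(\pi;R)=0$. In degrees $0$ and $1$ these agree with the homology and cohomology of $M$. The involution $g\mapsto g^{-1}$ extends to $R$, so Poincar\'e duality gives
\[ H_i(M;R)=0\quad\text{and}\quad H^i(M;R)=0\qquad\text{for }i\neq2. \]

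A finite complex homotopy equivalent to $M$ gives a finite complex $E_*$ of finitely generated free $R$-modules which computes these groups. The dual complex $\Hom_R(E_*,R)$ is exact above degree $2$, so it splits there. Thus $E_*$ is the sum of a contractible complex and a complex of projectives in degrees $0$, $1$ and $2$. The latter is exact in degrees $0$ and $1$, so it splits too. It follows that
\[ H_2(M;R)\oplus\bigoplus_{i\text{ odd}}E_i\ \cong\ \bigoplus_{i\text{ even}}E_i. \]
By Lemma \ref{Lemma:finite} we have $\chi(M)\geq0$, and if $\chi(M)=0$ then $H_2(M;R)=0$. By flatness, $H_2(M;R)$ is the module obtained from $H_2(\widetilde{M};\Q)$ by inverting $z-1$.
\end{proof}

\section{Links}

\begin{theorem}
\label{Thm:links}
If $M$ is a closed orientable $4$-manifold with $\chi(M)<0$ then the centre of $\pi_1(M)$ is trivial. In particular, the group of a $2$-link with at least two components has trivial centre.
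\end{theorem}

\begin{proof}
The first statement is part of Proposition \ref{Prop:euler}. For the second, recall from Section \ref{Sec:approach} that $\chi(M(L))=2-2\mu$.
\end{proof}

\section{Knots}

\begin{lemma}
\label{Lemma:torsionfree}
If $\chi(M)=0$ and $\pi$ is one-ended then $\zeta\pi$ is torsion-free.
\end{lemma}

\begin{proof}
Let $k$ be $\Z$ or a field. By duality and Proposition \ref{Prop:ends}(2), $H_3(\widetilde{M};k)\cong H^1(\pi;k\pi)=0$ and $H_4(\widetilde{M};k)=0$. So the only reduced integral homology of $\widetilde{M}$ is $H=H_2(\widetilde{M};\Z)$. The universal coefficient theorem, with $k=\F_\ell$ for each prime $\ell$, shows that $H$ is torsion-free.

Suppose that $z\in\zeta\pi$ has prime order $p$, and let $C=\langle z\rangle$. Every element of $H\otimes\Q$ is killed by $z^p-1$ and, by Proposition \ref{Prop:euler}, by a power of $z-1$. It is therefore killed by $z-1$. Hence $C$ acts trivially on $H$, and
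\[ H_2(C;H)\cong\{x\in H: px=0\}=0. \]

The spectral sequence $H_i(C;H_j(\widetilde{M}))\Rightarrow H_{i+j}(\widetilde{M}/C)$ has non-zero rows only for $j=0$ and $j=2$. The only differential which can affect $H_5(C;\Z)\cong\Z/p$ goes to $H_2(C;H)=0$. So $H_5(\widetilde{M}/C)\neq0$, which is impossible for a $4$-manifold.
\end{proof}

\begin{theorem}
\label{Thm:knots}
If $M$ is a closed orientable $4$-manifold with $\chi(M)=0$ then the centre of $\pi_1(M)$ is finitely generated. In particular, every $2$-knot group has finitely generated centre.
\end{theorem}

\begin{proof}
By Proposition \ref{Prop:ends}(1) we may assume that $\pi$ is one-ended. We may also assume that it has a central element $z\neq1$. By Lemma \ref{Lemma:torsionfree}, $z$ has infinite order. Put $G=\pi/\langle z\rangle$.

\medskip

\textbf{Case 1: $G$ is not one-ended.} Then $\zeta G$ is a finitely generated abelian group, by Proposition \ref{Prop:ends}(1). So is its subgroup $\zeta\pi/\langle z\rangle$, and hence so is $\zeta\pi$.

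\medskip

\textbf{Case 2: $G$ is one-ended.} By (\ref{Eq:shift}) and Proposition \ref{Prop:ends}(2), $H^i(\pi;\Z\pi)=0$ for $i\leq2$. Let $H=H_2(\widetilde{M};\Z)$. The spectral sequence of the universal cover gives an exact sequence
\[ 0\to H^2(\pi;\Z\pi)\to H^2(M;\Z\pi)\to\Hom_{\Z\pi}(H,\Z\pi). \]
By Proposition \ref{Prop:euler}, each element of $H$ is killed by $N(z-1)^k$ for some $N,k\geq1$. As $z$ has infinite order, this is not a zero divisor in $\Z\pi$, so the right-hand term vanishes. Hence $H^2(M;\Z\pi)=0$.

We now have $H^i(M;\Z\pi)=0$ for $i\leq2$, so by duality $H_j(\widetilde{M};\Z)=0$ for $j\geq2$. Thus $M$ is aspherical and $\pi$ is of type $FP$ over $\Z$. Its centre is finitely generated by Theorem \ref{Thm:centre}.

\medskip

For a $2$-knot $K$ we have $\chi(M(K))=0$, which gives the last statement.
\end{proof}

\chapter{Further work}

We finish with two questions that the proofs suggest but do not settle.

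\section{Centralisers}

Theorem \ref{Thm:quotient} shows that the rational Euler class of $\langle z\rangle\to\pi\to\pi/\langle z\rangle$ is nilpotent. Burghelea's conjecture \cite{Burghelea85} concerns the corresponding extension for the centraliser of any element of infinite order, in a group with a finite classifying space. Our theorem applies whenever that centraliser is of type $FP$ over $\Q$. In general a centraliser need not even be finitely generated, and then there is no finite set $S$ to work with. Can the finiteness of the ambient group be used instead?

\section{Positive characteristic}

Suppose that $\pi$ is of type $FP$ over $\Z$ and that $\pi/\zeta\pi$ is torsion-free. Must this quotient have finite cohomological dimension over $\Z$? The proof of Lemma \ref{Lemma:torsion} shows that a single integer kills all of its cohomology in high degrees. To go further by our method, one would need a substitute in characteristic $p$ for integration against the invariant measure $\lambda$.

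\end{document}
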